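# Finite element approximation of singular parabolic SPDEs with Whittle–Matérn noise in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence of a fully discrete finite element method for semilinear parabolic equations in three dimensions whose Whittle–Matérn noise is too rough for the solution to be a function. The nonlinearity is a polynomial of any degree, the operators need not be selfadjoint or commute, and the meshes are only assumed to be quasi-uniform. The method is renormalized by finitely many local counterterms, which are determined by the mesh. Up to the explosion time it converges at an explicit algebraic rate, and the limit does not depend on the meshes. On the torus with smooth coefficients this holds in the whole subcritical regime. For the dynamical $\Phi^4_3$ model the rate is almost $1$ on the torus and almost $1/2$ on every convex polyhedron.

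## 1. Introduction

We study semilinear stochastic evolution equations
$$du=\big(-A_1u+P(u)\big)\,dt+A_2^{-\gamma}\,dW,\qquad u(0)=0, \tag{1.1}$$
on a three-dimensional domain $\mathcal D$. Here $W$ is a cylindrical Wiener process on $L^2(\mathcal D)$, $P$ is a polynomial of degree $n$, and
$$A_j=\alpha_j-\nabla\cdot\mathcal A_j\nabla+b_j\cdot\nabla,\qquad j=1,2,$$
are elliptic operators (see Assumption 2.1). For $P=0$ the solution has spatial regularity just below $\beta=2\gamma-1/2$. We are interested in $0\le\gamma<1/4$. Then $u$ is a distribution, $P(u)$ has no classical meaning, and (1.1) must be renormalized. The equation is *subcritical* if
$$\varepsilon:=2+(n-1)\beta>0.$$
The dynamical $\Phi^4_3$ model is the case $P(u)=-u^3$, $\gamma=0$, where $\varepsilon=1$. The number of divergent terms tends to infinity as $\varepsilon\to0$.

Auestad, Fuglstad, Jakobsen and Lang [1] discretize the linear equation by applying one finite element method to both $A_1$ and $A_2^{-\gamma}$. They prove strong rates in $L^2(\mathcal D)$, which in three dimensions requires $\gamma>1/4$. Surfaces are treated in [2]. Below this threshold, solutions of nonlinear equations are constructed by regularity structures [8, 17], paracontrolled calculus [16] or renormalization group methods [9, 20]. See [13] for $\Phi^4_3$ on a cube and [6] for variable coefficients.

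The known convergence theorems for discretizations of singular equations concern lattices or Fourier modes. They include lattice approximations of $\Phi^4_3$ [18, 29] and of the generalized KPZ equation [7], and rates for spectral approximations of $\Phi^4_2$ [23, 24]. The general framework of [10] leaves the stochastic estimates to be checked for each scheme. Sharp rates for approximations of the KPZ equation are studied in [14]. Finite elements for singular SPDEs are named as a direction for future research in [30]. Brower et al. [5] observed numerically that finite element $\phi^4$ theories on irregular meshes need position-dependent counterterms, and they proposed perturbative ones. We know of no published convergence theorem on unstructured meshes, even for $\Phi^4_3$.

Three things stand in the way. Without translation invariance, the divergent expectations oscillate on the scale of the mesh and must be bounded pointwise. The discrete heat kernel is only Lipschitz in space and is discontinuous in time, whereas the solution theories use smooth kernels. Finally, for $\gamma>0$ the noise has long-range correlations.

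We establish the following.

1. One explicit rule determines local counterterms for the method of [1], for every mesh and every subcritical polynomial (Section 2).
2. The renormalized method has the same limit as the renormalized equation with mollified noise, and converges at an explicit rate (Theorem 3.1 and Corollary 3.2). This holds for all $\varepsilon>0$ on the torus with smooth coefficients, and for $\varepsilon>3/4$ on every convex polyhedron.
3. For $\Phi^4_3$ the rate is almost $1$ on the torus and almost $1/2$ on convex polyhedra (Section 5).

The theorem holds up to the explosion time, in probability and pathwise. We do not prove global existence or mean-square rates, and we do not analyse the cost of computing the counterterms.

The proof uses the effective force of Kupiainen [20] and Duch [9], including Duch's order of induction and his treatment of the remainder. A discrete flow for a hierarchical model appears in [11]. Estimating fluctuations by Malliavin derivatives follows an idea from [19, 22], and conditioning on the past is borrowed from stochastic sewing [21]. What we add is Lemma 4.3. It bounds the effective force pointwise after conditioning, and against test functions that are merely square integrable. The kernels then need less than two derivatives, in one variable and above the mesh scale only, and finite element kernels have that much regularity.

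Section 2 contains the assumptions and the counterterms, and Section 3 the method and the results. Section 4 gives the proof and Section 5 examples. The finite element estimates are proved in Appendix A.

## 2. Preliminaries and notation

Let $H=L^2(\mathcal D)$, with norm $\|\cdot\|$. The norm of $L^r(\mathcal D)$ is $\|\cdot\|_{L^r}$. We fix $T>0$, write $\mathbf x=(t,x)$ and $\mathbf y=(s,y)$ for points of $[0,T]\times\mathcal D$, and set $|\mathbf x-\mathbf y|=|t-s|^{1/2}+|x-y|$. The natural filtration of $W$ is $(\mathcal F_t)$, taken to be trivial for $t\le0$. Operators are identified with their kernels. Constants $c,C$ may change between occurrences and never depend on the discretization parameters.

### Model

**Assumption 2.1.**

- **(M1)** Either $\mathcal D\subset\mathbb R^3$ is a bounded convex polyhedron and $V=H^1_0(\mathcal D)$, or $\mathcal D=\mathbb R^3/\mathbb Z^3$ and $V=H^1(\mathcal D)$.
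- **(M2)** $A_1$ and $A_2$ are defined by forms
$$a_j(u,v)=\int_{\mathcal D}\mathcal A_j\nabla u\cdot\nabla v+(b_j\cdot\nabla u)v+\alpha_juv\,dx$$
that are coercive on $V$. The matrices $\mathcal A_j$ are symmetric and uniformly positive definite, $\mathcal A_j$ and $b_j$ are Lipschitz, and $\alpha_j$ is bounded.
- **(M3)** $P(x,u)=\sum_{m=0}^nP_m(x)u^m$, with $n\ge2$ and $P_m\in L^\infty(\mathcal D)$.
- **(M4)** $0\le\gamma<1/4$ and $\varepsilon>0$.

Then $D(A_j)=D(A_j^*)=H^2\cap V$ [15, Chapter 3]. The heat kernels of $A_j$ and their time derivatives satisfy Gaussian upper bounds [26, Chapter 6]. We write $S(t)=e^{-tA_1}$ and $B=A_2^{-\gamma}$.

### Finite element approximation

**Assumption 2.2.**

- **(N1)** $V_h\subset V$ is the space of continuous piecewise linear functions on a quasi-uniform, shape regular simplicial mesh of size $h$. The Galerkin operators are $A_{j,h}$, and $\pi_h$ is the $H$-orthogonal projection onto $V_h$.
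- **(N2)** There is $q\in[2,\infty)$ with $q>3/(2\varepsilon)$ such that, for $A=A_1$ and $A=A_1^*$ with corresponding Ritz projection $R_h$,
$$\|f\|_{W^{2,q}}+h^{-2}\|f-R_hf\|_{L^q}\le C\|Af\|_{L^q}.$$
- **(N3)** The time step satisfies $C^{-1}h^2\le\Delta t\le Ch^2$.

**Remark 2.3.** For $q=2$ the inequality in (N2) is the Aubin–Nitsche estimate. It always holds under Assumption 2.1, for $A_2$ and $A_2^*$ as well. So (N2) is automatic if $\varepsilon>3/4$.

On the torus with smooth coefficients the inequality holds for all $q\in[2,\infty)$. This follows from $W^{2,q}$ regularity and the $W^{1,q}$ stability of $R_h$, by duality; see [27] and [4, Chapter 8], whose arguments apply to periodic problems. By odd reflection it also holds for all these $q$ on a cube when $A_1=\alpha_1-\Delta$ with constant $\alpha_1$. In both cases (N2) does not restrict $\varepsilon$.

### Quadrature for the fractional power

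For $\gamma>0$ we follow [1] and set $B_h=Q_k^{-\gamma}(A_{2,h})\pi_h$, where $Q_k^{-\gamma}$ is the sinc quadrature of [3] with resolution $k$. Its error in operator norm is at most $Ce^{-c/k}$, uniformly in $h$ [3, Theorem 3.2]. We take $k$ to be a small multiple of $1/|\log h|$, so that
$$\|B_h-A_{2,h}^{-\gamma}\pi_h\|_{L(H)}\le Ch^3. \tag{2.1}$$
For $\gamma=0$ we set $B_h=\pi_h$.

### Renormalization

We use two approximations of (1.1), both called *schemes*. Each has the form
$$u=K\big(\xi+\mathcal P(u)\big),\qquad Kf(t)=\int_0^{\underline t}U(t,s)f(s)\,ds. \tag{2.2}$$
The *mollified scheme*, with parameter $\ell\in(0,1]$, has
$$\underline t=t,\qquad U(t,s)=S(t-s),\qquad \xi(t)=\ell^{-2}S(\ell^2)B\big(W(t)-W((t-\ell^2)^+)\big).$$
The *finite element scheme* has $\underline t=\Delta t\lfloor t/\Delta t\rfloor$ and
$$U(t,s)=(I+\Delta tA_{1,h})^{-(\underline t-\underline s)/\Delta t}\pi_h,\qquad \xi(t)=\Delta t^{-1}B_h\big(W(\underline t+\Delta t)-W(\underline t)\big).$$
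The renormalized nonlinearity $\mathcal P$ is obtained from $(K,\xi)$ by the same rule in both cases.

For integers $i,m\ge0$ define the degree
$$d(i,m)=\beta-2+i\varepsilon-m\beta=(i-1)\varepsilon+(n-m)\beta.$$
For $i\ge1$ define the number of Taylor terms to be subtracted,
$$\tau(i,m)=\begin{cases}0,& d(i,m)>0,\\ 2,& d(i,m)\le-1,\ i\ge2,\ m\ge1,\\ 1,&\text{otherwise.}\end{cases}$$

We identify symmetric $m$-linear forms with homogeneous polynomials. For a form $G$ that takes space-time functions to space-time functions, and with $\tau=\tau(i,m)$, let
$$\begin{aligned}\operatorname{Loc}^{i,m}G(\phi)(\mathbf x)={}&1_{\tau\ge1}\,G(1,\dots,1)(\mathbf x)\,\phi(\mathbf x)^m\\&+1_{\tau=2}\,m\,G(\mathsf X_x,1,\dots,1)(\mathbf x)\cdot\phi(\mathbf x)^{m-1}\nabla\phi(\mathbf x).\end{aligned}$$
Here $\mathsf X_x(y)=y-x$. On the torus, $\mathsf X_x(y)$ is a fixed smooth periodic function of $y-x$ that equals $y-x$ near zero. The map $\operatorname{Loc}^{i,m}$ is a projection.

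Given deterministic forms $\mathcal P^{i,m}$ in the range of $\operatorname{Loc}^{i,m}$, put $\mathcal P_\lambda=\sum_{i\ge1}\sum_m\lambda^i\mathcal P^{i,m}$. Let $F=\sum\lambda^iF^{i,m}$ be the formal power series in $\lambda$ that solves
$$F(\phi)=\mathcal P_\lambda\big(\phi+K(\xi+F(\phi))\big). \tag{2.3}$$
The form $F^{i,m}$ is $m$-linear in $\phi$ and polynomial in $\xi$. It vanishes for $m>1+i(n-1)$. We fix the counterterms by requiring
$$\operatorname{Loc}^{i,m}\mathbb EF^{i,m}(\phi)=1_{i=1}P_m\phi^m. \tag{2.4}$$

Say that $(i',m')$ *precedes* $(i,m)$ if $i'<i$, or if $i'=i$ and $m'>m$. The difference $F^{i,m}-\mathcal P^{i,m}$ involves only counterterms with preceding indices, so (2.4) has exactly one solution. Only finitely many $\mathcal P^{i,m}$ are nonzero, and we set $\mathcal P=\mathcal P_1$. Thus
$$\mathcal P(u)=P(u)+\sum_{m=0}^{n-1}c_m(t,x)u^m+\sum_{m=1}^{n-1}c_m'(t,x)\cdot u^{m-1}\nabla u. \tag{2.5}$$

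The case $i=1$ of (2.4) is Wick ordering. Gradient terms occur only if $\varepsilon\le1/2$, in which case $q>3$. We denote the maximal solution of the mollified scheme by $u_\ell$.

## 3. Numerical method and convergence results

For the finite element scheme the coefficients in (2.5) are constant on each time step. With $t_\nu=\nu\Delta t$ and $u^0=0$, equation (2.2) reads
$$(I+\Delta tA_{1,h})u^{\nu+1}=u^\nu+\Delta t\,\pi_h\mathcal P(u^\nu)+B_h\big(W(t_{\nu+1})-W(t_\nu)\big), \tag{3.1}$$
where $\mathcal P$ is evaluated at time $t_\nu$. We set $u_{h,\Delta t}(t)=u^\nu$ on $[t_\nu,t_{\nu+1})$. For $P=0$ this is the method of [1]. The counterterms are deterministic and can be computed in advance from (2.4) by Wick's formula.

The rate is
$$\theta_*=\min\Big\{1,\ \varepsilon,\ 2-\tfrac3q,\ \min_{(i,m)}\Big[d(i,m)+\min\big(\tau(i,m),2-\tfrac3q\big)\Big]\Big\}. \tag{3.2}$$
The inner minimum runs over $i\ge2$ and $m\ge0$, omitting the pairs with $m=0$ and $d(i,0)\le0$. If $P$ is odd in $u$, it runs over odd $m$ only.

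We have $\theta_*>0$. Indeed, the degrees form a discrete set, and $d(i,m)\ge2\varepsilon-2>-(2-3/q)$ for $i\ge2$, $m\ge1$.

Errors are measured in the Besov-type norms
$$\|f\|_{\rho,t}=\sup_{0<\mu\le1}\mu^\rho\,\|S(\mu^2)f\|_{L^p((0,t)\times\mathcal D)}.$$
The norm of $u_\ell$ is infinite if $u_\ell$ explodes before time $t$. For $\rho'>\rho$, the formula $A_1^{-\rho'/2}=c\int_0^\infty r^{\rho'/2-1}S(r)\,dr$ shows that $\|f\|_{\rho,t}$ controls the $L^p((0,t)\times\mathcal D)$ norm of $A_1^{-\rho'/2}f$.

**Theorem 3.1.** *Suppose that Assumptions 2.1 and 2.2 hold. Let $0<\theta<\theta_*$ and $\rho>\theta-\beta$, and let $p<\infty$ be large enough. There are a random time $T^*\in(0,T]$ and a random distribution $u$ on $(0,T^*)\times\mathcal D$, both independent of the meshes, such that the following hold for every $t\le T$.*

*(a) As $\ell\to0$,* $\ \mathbb P\big(t<T^*,\ \|u-u_\ell\|_{\rho,t}>\ell^\theta\big)\to0$.

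*(b) As $h\to0$,* $\ \mathbb P\big(t<T^*,\ \|u-u_{h,\Delta t}\|_{\rho,t}>h^\theta\big)\to0$.

*(c) The time $T^*$ is maximal. There is $\rho_0\in(-\beta,\rho)$ such that, almost surely on $\{T^*<t\}$, $\|u_{2^{-J}}\|_{\rho_0,t}\to\infty$ as $J\to\infty$.*

Part (a) defines the renormalized solution of (1.1), and part (b) says that the finite element method computes it. The convergence also holds pathwise.

**Corollary 3.2.** *In the setting of Theorem 3.1, let $h_\nu\to0$ satisfy $\sum_\nu|\log h_\nu|^{-r}<\infty$ for some $r>0$. Then, almost surely, for every $t<T^*$ there is $M<\infty$ with*
$$\|u-u_{h_\nu,\Delta t_\nu}\|_{\rho,t}\le Mh_\nu^\theta\qquad\text{for all }\nu.$$

**Remark 3.3.** The relation between $\rho$ and $\theta$ is the best one that approximation theory allows. Take $P=0$ and $A_1=A_2=1-\Delta$ on the torus, and let $\rho>-\beta$. The covariance of $u(t)$ in $H^{-\rho}$ has eigenvalues comparable to $\nu^{-1-2(\rho+\beta)/3}$, $\nu\ge1$. Summing over $\nu>\dim V_h$ shows that every $V_h$-valued approximation has root mean square error at least $ch^{\rho+\beta}$.

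## 4. Proof of Theorem 3.1

Fix $\theta<\theta_*$. Choose $\sigma\in(0,2-3/q)$, with $\sigma>1$ if $q>3$, and $a\in(0,3/2-2\gamma)$. We take them so close to their upper endpoints that
$$\theta<\sigma,\qquad\theta<d(1,0)+1+a,\qquad\theta<d(i,m)+\min(\tau(i,m),\sigma) \tag{4.1}$$
for all pairs in (3.2). The second inequality is possible because $\theta<\varepsilon$.

Note that $d(i,m)\ge d(1,0)$ for $i\ge1$, and that $\sigma-\theta>1$ if gradient counterterms occur. All gradient terms below are omitted if $\sigma<1$. We also fix $I$ with $d(I+1,0)>1$, and consider only orders $i\le I$.

Let $\mu_j=2^{-j}$. A scheme has *level* $J$ if $\ell$, respectively $\Delta t^{1/2}$, lies in $[\mu_J/2,\mu_J]$. In this section we write $h=\mu_J$, which changes only constants. We compare two schemes of the same level. Objects of the second carry a tilde, and $\delta X=X-\tilde X$.

### Decomposition into scales

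Let $\vartheta$ be a smooth probability density supported in $[1,2]$. Put $\vartheta_j(t)=\mu_j^{-2}\vartheta(t/\mu_j^2)$ for $j\ge0$, and $\vartheta_{-1}=0$. For a function $g$ on $[0,\infty)$ write
$$U[g]f(t)=\int_0^tg(t-s)U(t,s)f(s)\,ds.$$
Since $U(t,r)U(r,s)=U(t,s)$, we have $U[g]U[g']=U[g*g']$. For $0\le j<J$ set
$$K_j'=U[\vartheta_j+\vartheta_{j-1}],\qquad K_j''=U[1*(\vartheta_j-\vartheta_{j-1})],\qquad K_j=K_j'K_j''.$$
Then $K_0+\dots+K_j=U[1*\vartheta_j*\vartheta_j]$. Finally, let
$$K_J=K-\sum_{j<J}K_j,\qquad K_J'=h^{-2}K_J,\qquad K_J''=h^2\,\mathrm{Id},$$
$$K_{>j}=\sum_{l>j}K_l,\qquad O_j=S(\mu_j^2)K_{>j}.$$

Two support properties will be used. For $j\ge0$, the operator $K_{>j}$ involves only time lags of at most $4\mu_j^2$. For $j<J$, the operators $K_j'$ and $K_j''$ involve only time lags of at least $\mu_j^2$.

We next define norms for the arguments of our forms. Let
$$w_{j,\mathbf x}(\mathbf y)=1+|\mathbf x-\mathbf y|/\mu_j,\qquad e=(|\mathbf y-\mathbf y'|+h)/\mu_j.$$
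Given $\varsigma\in(0,2)$ and $L\ge0$, consider the supremum, over $|\mathbf y-\mathbf y'|\le\mu_j$, of $w_{j,\mathbf x}(\mathbf y)^{-L}$ times
$$|\phi(\mathbf y)|+e^{-\varsigma}|\phi(\mathbf y')-\phi(\mathbf y)|$$
if $\varsigma\le1$, and times
$$\begin{aligned}|\phi(\mathbf y)|+\mu_j|\nabla\phi(\mathbf y)|&+e^{-\varsigma}|\phi(\mathbf y')-\phi(\mathbf y)-\nabla\phi(\mathbf y)\cdot(y'-y)|\\&+\mu_je^{1-\varsigma}|\nabla\phi(\mathbf y')-\nabla\phi(\mathbf y)|\end{aligned}$$
if $\varsigma>1$. We call this supremum $|\phi|_{j,\mathbf x,L}$ when $\varsigma=\sigma-\theta$, and $|\phi|^+_{j,\mathbf x,L}$ when $\varsigma=\sigma$. These are weighted Hölder norms that ignore distances below $h$. We have $|\phi|_{j,\mathbf x,L}\le C|\phi|^+_{j,\mathbf x,L}$, and both norms satisfy
$$|\phi|_{l,\mathbf x',L}\le Cw_{j,\mathbf x}(\mathbf x')^L|\phi|_{j,\mathbf x,L},\qquad l\ge j. \tag{4.2}$$

For random variables, let $D$ be the Malliavin derivative with respect to $W$, and put
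$$\|X\|_{j,x}=\|X\|_{L^2(\Omega)}+\|\omega_{j,x}DX\|_{L^2(\Omega\times\mathbb R_+\times\mathcal D)},\qquad\omega_{j,x}(y)=\Big(1+\frac{|x-y|}{\mu_j}\Big)^a.$$

The next lemma contains all the estimates we need on the schemes. It is proved in Appendix A.

**Lemma 4.1.** *Let $j<J$, $L\ge0$ and $\Theta\in\{K_j'',O_j\}$. Then*

*(a)* $|K_j'(\cdot,\mathbf r)|^+_{j,\mathbf x,L}+(\mu_j/h)^\theta|\delta K_j'(\cdot,\mathbf r)|_{j,\mathbf x,L}\le C_L\,\mu_j^{-5}w_{j,\mathbf x}(\mathbf r)^{-L}$;

*(b)* $\|w_{j,\mathbf x}^L\Theta(\mathbf x,\cdot)\|_{L^2}+(\mu_j/h)^\theta\|w_{j,\mathbf x}^L\delta\Theta(\mathbf x,\cdot)\|_{L^2}\le C_L\,\mu_j^{-1/2}$;

*(c)* $\big\|w_{J,\mathbf x}^L\big(|K_J'(\mathbf x,\cdot)|+h|\nabla_xK_J'(\mathbf x,\cdot)|\big)\big\|_{L^{p'}}\le C_{L,p}\,h^{-5/p}$ *for* $5<p\le\infty$, *where* $1/p+1/p'=1$;

*(d)* $\|\Theta\xi(\mathbf x)\|_{j,x}+(\mu_j/h)^\theta\|\delta(\Theta\xi)(\mathbf x)\|_{j,x}\le C\mu_j^\beta$. *This also holds for $j=J$ and $\Theta=K_J''$.*

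**Lemma 4.2.** *Let all random variables lie in a fixed finite sum of Wiener chaoses.*

*(a) We have $\|XY\|_{j,x}\le C\|X\|_{j,x}\|Y\|_{j,x}$ and $\|X\|_{L^r(\Omega)}\le C_r\|X\|_{j,x}$ for $r<\infty$. Conditional expectation given $\mathcal F_t$ is a contraction for $\|\cdot\|_{j,x}$. Moreover, $\|X\|_{j,x}\le\omega_{j,x}(x')\|X\|_{l,x'}$ for $l\ge j$.*

*(b) Let $l\ge j$, and let $(t_Q,x_Q)$ be points of a parabolic grid of width comparable to $\mu_l$, within distance $C\mu_j$ of $\mathbf x$. Suppose that $X_Q$ is centred and depends only on the increments of $W$ in $[t_Q-C\mu_l^2,t_Q+C\mu_l^2]$. Then*
$$\Big\|\sum_QX_Q\Big\|_{j,x}^2\le C(\mu_j/\mu_l)^{3-2a}\sum_Q\|X_Q\|_{l,x_Q}^2.$$

*Proof.* Part (a) follows from the Leibniz rule, hypercontractivity for Hilbert-valued chaoses, and the identity $D\mathbb E[X|\mathcal F_t]=1_{[0,t]}\mathbb E[DX|\mathcal F_t]$; see [25].

For (b), fix $(s,y)$. The points $Q$ with $D_{s,y}X_Q\ne0$ lie in a bounded number of time layers. Since $2a<3$, summing over them gives
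$$\omega_{j,x}(y)^2\sum_Q\omega_{l,x_Q}(y)^{-2}\le C(\mu_j/\mu_l)^{3-2a}.$$
The Cauchy–Schwarz inequality now bounds the derivative of $\sum X_Q$. The Gaussian Poincaré inequality bounds its $L^2(\Omega)$ norm. ∎

### The effective force

For $-1\le j\le J$, let $F_j=\sum\lambda^iF_j^{i,m}$ solve (2.3) with $K_{>j}$ in place of $K$. Thus $F_{-1}=F$ and $F_J=\mathcal P_\lambda$. Put $\Delta_l=F_{l-1}-F_l$ for $0\le l\le J$. Uniqueness of formal solutions gives
$$F_{l-1}(\phi)=F_l\big(\phi+K_l(\xi+F_{l-1}(\phi))\big). \tag{4.3}$$

Each $\Delta_l^{i,m}(\phi)(\mathbf x)$ is a finite sum of iterated integrals with kernels $K_{>l-1}$ or $K_{>l}$. It depends on $\phi$ only at times up to $t$, and so does $F_l^{i,m}(\phi)(\mathbf x)$. For $l\ge1$ it depends only on the increments of $W$ in $[t-C\mu_l^2,t+h^2]$.

Write $X\lesssim Y$ if $X\le C_\kappa\mu^{-\kappa}Y$ for every $\kappa>0$, where $\mu$ is the finest scale appearing in the estimate. Let $\mathbb E_{j,t}=\mathbb E[\,\cdot\,|\mathcal F_{t-\mu_j^2}]$ for $j<J$, and let $\mathbb E_{J,t}$ be the identity.

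We say that a random form $G$ *has degree $d$ at scale $j$* if the following two bounds hold for every $L$ and $\mathbf x$, and all deterministic $\boldsymbol\phi=(\phi_1,\dots,\phi_m)$ with $|\phi_b|_{j,\mathbf x,L}\le1$:
$$\|\mathbb E_{j,t}\,G(\boldsymbol\phi)(\mathbf x)\|_{j,x}\lesssim\mu_j^d, \tag{4.4}$$
$$\Big\|\int\psi\,G(\boldsymbol\phi)\Big\|_{j,x}\lesssim\mu_j^{d+5/2}\|\psi\|_{L^2}. \tag{4.5}$$
In (4.5), $\psi$ is any deterministic function supported within distance $\mu_j$ of $\mathbf x$. Constants may depend on $L$.

**Lemma 4.3.** *For $1\le i\le I$ and $0\le j\le J$, the forms $F_j^{i,m}$ and $\Delta_j^{i,m}$ have degree $d(i,m)$ at scale $j$. The forms $\delta F_j^{i,m}$ and $\delta\Delta_j^{i,m}$ satisfy the same bounds with an additional factor $(h/\mu_j)^\theta$, provided that $|\phi_b|^+_{j,\mathbf x,L}\le1$.*

*Proof.* Suppose that the statement holds, at all scales, for all pairs preceding $(i,m)$. Write $d=d(i,m)$.

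*Step 1: the increments.* By (4.3), $\Delta_l^{i,m}(\boldsymbol\phi)$ is a finite linear combination of terms
$$\int F_l^{i_0,m_0}\big(\boldsymbol\phi_0,K_l'(\cdot,\mathbf r_1),\dots,K_l'(\cdot,\mathbf r_v)\big)\prod_{b=1}^vY_b(\mathbf r_b)\,d\mathbf r_1\cdots d\mathbf r_v,\qquad v\ge1. \tag{4.6}$$
Each $Y_b$ is either $K_l''\xi$, in which case we set $(i_b,m_b)=(0,0)$, or $K_l''F_{l-1}^{i_b,m_b}(\boldsymbol\phi_b)$. The lists $\boldsymbol\phi_0,\dots,\boldsymbol\phi_v$ partition $\boldsymbol\phi$, and $i_0+\dots+i_v=i$.

We have $i_b<i$ for $b\ge1$. If $i_0=i$, then $m_0=m+v>m$. So all the forms in (4.6) precede $(i,m)$. The degrees add up:
$$d(i_0,m_0)+\sum_{b=1}^v\big(2+d(i_b,m_b)\big)=d. \tag{4.7}$$

Let $l<J$ first. Write $F_{l-1}=F_l+\Delta_l$, and split $K_l''(\mathbf r,\cdot)$ into pieces of diameter $\mu_l$. By (4.5), (4.2), Lemma 4.1(b),(d) and Lemma 4.2(a),
$$\|Y_b(\mathbf r)\|_{l,x}\lesssim\mu_l^{2+d(i_b,m_b)}w_{l,\mathbf x}(\mathbf r)^{L'} \tag{4.8}$$
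for some $L'\ge L$ that depends on $L$.

Apply the induction hypothesis to $F_l^{i_0,m_0}$ with weight exponent $L'+6$. By Lemma 4.1(a), the argument $K_l'(\cdot,\mathbf r_b)$ contributes a factor $\mu_l^{-5}w_{l,\mathbf x}(\mathbf r_b)^{-L'-6}$, and $\int\mu_l^{-5}w_{l,\mathbf x}^{-6}\le C$. The product inequality in Lemma 4.2(a), together with (4.7), gives (4.5) for $\Delta_l^{i,m}$.

For (4.4), observe that the integrand in (4.6) vanishes at $\mathbf x$ unless every $\mathbf r_b$ has time coordinate at most $t-\mu_l^2$. In that case every $Y_b(\mathbf r_b)$ is $\mathcal F_{t-\mu_l^2}$-measurable. Hence $\mathbb E_{l,t}$ acts only on $F_l^{i_0,m_0}$, and the same computation applies.

If $l=J$, then (4.8) follows from (4.4) and Lemma 4.1(d). The form $F_J^{i_0,m_0}=\mathcal P^{i_0,m_0}$ is deterministic and local. Inserting $1$ and $\mathsf X_x$ in (4.4) shows that its coefficients are $\lesssim h^{d(i_0,m_0)}$ and, for the gradient term, $\lesssim h^{d(i_0,m_0)+1}$. Lemma 4.1(c) with $p=\infty$ gives (4.4) for $\Delta_J^{i,m}$, and (4.5) follows by integration.

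For $\delta\Delta_l^{i,m}$ there is nothing to add when $l=J$. For $l<J$, expand the difference of (4.6) one factor at a time. If the difference falls on a form, all arguments of that form are bounded in $|\cdot|^+$. If it falls on $K_l'$, we use the norm $|\cdot|$ and Lemma 4.1(a). If it falls on $K_l''$ or $K_l''\xi$, we use Lemma 4.1(b) or (d). Each case gains the factor $(h/\mu_l)^\theta$.

*Step 2: the expectation.* We drop the superscripts and put $\tau=\tau(i,m)$. We have $F_j=\mathcal P^{i,m}+\sum_{l>j}\Delta_l$. Condition (2.4) therefore gives
$$\mathbb EF_j=1_{i=1}P_m\phi^m-\sum_{l\le j}\operatorname{Loc}\mathbb E\Delta_l+\sum_{l>j}(1-\operatorname{Loc})\mathbb E\Delta_l. \tag{4.9}$$
By (4.4), the deterministic forms $\mathbb E\Delta_l$ are bounded *pointwise*:
$$|\mathbb E\Delta_l(\boldsymbol\phi)(\mathbf x)|\lesssim\mu_l^d\prod_b|\phi_b|_{l,\mathbf x,L}. \tag{4.10}$$

Let $|\phi_b|_{j,\mathbf x,L}\le1$. The first term of (4.9) is bounded at $\mathbf x$, and it is present only if $d\le0$.

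For $l\le j$ we use $|\mathsf X_x|_{l,\mathbf x,1}\le C\mu_l$ to get
$$|\operatorname{Loc}\mathbb E\Delta_l(\boldsymbol\phi)(\mathbf x)|\lesssim1_{\tau\ge1}\mu_l^d+1_{\tau=2}\mu_l^{d+1}\mu_j^{-1}.$$
The exponents of $\mu_l$ that occur here are nonpositive. So the first sum in (4.9) is $\lesssim\mu_j^d$.

The second sum vanishes in three cases. If $i=1$, then $\Delta_l$ is a multiple of $\phi^m$. If $m=0$ and $d\le0$, then $\operatorname{Loc}$ is the identity. If $P$ is odd and $m$ is even, then $\mathbb E\Delta_l=0$ by the symmetry $W\mapsto-W$. In all other cases (4.1) applies, and we expand the arguments around $\mathbf x$.

If $\tau=1$, write $\phi_b=\phi_b(\mathbf x)+\phi_b^\sharp$. If $\tau=2$, write $\phi_b=\phi_b(\mathbf x)+\nabla\phi_b(\mathbf x)\cdot\mathsf X_x+\phi_b^\sharp$. Since $h\le\mu_l$, the definition of the norms gives, with $\varsigma=\sigma-\theta$,
$$|\phi_b^\sharp|_{l,\mathbf x,L+3}\le C(\mu_l/\mu_j)^{\min(\tau,\varsigma)},\qquad|\nabla\phi_b(\mathbf x)\cdot\mathsf X_x|_{l,\mathbf x,1}\le C\mu_l/\mu_j.$$
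After subtracting $\operatorname{Loc}$, every remaining term contains a remainder $\phi_b^\sharp$ or two linear factors. By (4.10),
$$|(1-\operatorname{Loc})\mathbb E\Delta_l(\boldsymbol\phi)(\mathbf x)|\lesssim\mu_j^d(\mu_l/\mu_j)^{d+\min(\tau,\varsigma)}. \tag{4.11}$$
This also holds for $\tau=0$, by (4.2). The exponent is positive by (4.1), so $|\mathbb EF_j(\boldsymbol\phi)(\mathbf x)|\lesssim\mu_j^d$.

For $\mathbb E\,\delta F_j$ we repeat the argument with $\varsigma=\sigma$. Each term now carries a factor $(h/\mu_l)^\theta$. The exponent in (4.11) becomes $d+\min(\tau,\sigma)-\theta$, which is again positive by (4.1).

*Step 3: the fluctuation.* We have $F_j-\mathbb EF_j=\sum_{l>j}(\Delta_l-\mathbb E\Delta_l)$.

By the finite memory of $\Delta_l$, the operator $\mathbb E_{j,t}$ annihilates $(\Delta_l-\mathbb E\Delta_l)(\boldsymbol\phi)(\mathbf x)$ for $l>j+C$. For the remaining $l$ we use $\mathbb E_{j,t}=\mathbb E_{j,t}\mathbb E_{l,t}$ and Step 1. Together with Step 2, this proves (4.4) for $F_j$ and for $\delta F_j$.

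For (4.5), split the support of $\psi$ into cells $Q$ of diameter at most $\mu_l$. Apply Lemma 4.2(b) to $X_Q=\int_Q\psi\,(\Delta_l-\mathbb E\Delta_l)(\boldsymbol\phi)$. By Step 1 and (4.2),
$$\begin{aligned}\Big\|\int\psi\,(\Delta_l-\mathbb E\Delta_l)(\boldsymbol\phi)\Big\|_{j,x}&\lesssim(\mu_j/\mu_l)^{3/2-a}\mu_l^{d+5/2}\|\psi\|_{L^2}\\&=(\mu_l/\mu_j)^{d+1+a}\mu_j^{d+5/2}\|\psi\|_{L^2}.\end{aligned}$$
Since $d+1+a>\theta$, this is summable over $l>j$, also after inserting the factor $(h/\mu_l)^\theta$. The expectation was bounded in Step 2. This completes the induction. ∎

We now turn these moment bounds into pathwise bounds with random arguments. Let $\kappa>0$ be small, and let $p>10(1+I(n-1))/\kappa$. Write $\|\cdot\|_t$ for the norm of $L^p((0,t)\times\mathcal D)$, which is zero for $t\le0$.

**Lemma 4.4.** *There is a random variable $\Xi\ge1$, with all moments bounded uniformly over pairs of schemes of the same level, such that the following holds for both schemes. Let*
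$$0\le j\le l\le J,\qquad l'\in\{l-1,l\},\qquad k_1,\dots,k_m\le l',\qquad\Theta\in\{K_j'',O_j\}.$$
*Then, for all functions $f_1,\dots,f_m$ and all $t\le T$,*
$$\|\Theta\xi\|_t\le\Xi\mu_j^{\beta-\kappa},\qquad\big\|\Theta F_{l'}^{i,m}(K'_{k_1}f_1,\dots,K'_{k_m}f_m)\big\|_t\le\Xi\mu_j^2\mu_l^{d(i,m)-\kappa}\prod_b\|f_b\|_t. \tag{4.12}$$
*The differences between the two schemes, with the same $f_b$, satisfy these bounds with the additional factors $(h/\mu_j)^\theta$ and $(h/\mu_l)^\theta$, respectively. If $\Theta=K_j''$ and $j<J$, then $\|f_b\|_t$ may be replaced by $\|f_b\|_{t-\mu_j^2}$.*

*Proof.* Let $l'<J$. The operator in (4.12) has the kernel
$$\mathcal T(\mathbf x;\mathbf r_1,\dots,\mathbf r_m)=\Theta F_{l'}^{i,m}\big(K_{k_1}'(\cdot,\mathbf r_1),\dots,K_{k_m}'(\cdot,\mathbf r_m)\big)(\mathbf x).$$
By Lemma 4.3, $F_{l'}^{i,m}$ has degree $d=d(i,m)$ at scale $l$. For $j<J$, split space-time into cells $Q$ of diameter at most $\mu_l$, with points $\mathbf x_Q\in Q$. By (4.5), (4.2) and Lemma 4.1(a), for each $r<\infty$,
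$$\|\mathcal T\|_{L^r(\Omega)}\lesssim\mu_l^d\sum_Q\mu_l^{5/2}\|\Theta(\mathbf x,\cdot)\|_{L^2(Q)}\prod_b\mu_{k_b}^{-5}w_{k_b,\mathbf x_Q}(\mathbf r_b)^{-6}.$$

The $L^{p'}(d\mathbf r_1\cdots d\mathbf r_m)$ norm of the product is at most $C\mu_l^{-5m/p}$. By Lemma 4.1(b) and the Cauchy–Schwarz inequality,
$$\sum_Q\mu_l^{5/2}\|\Theta(\mathbf x,\cdot)\|_{L^2(Q)}\le C\mu_j^2.$$
By Minkowski's inequality, all moments of $\|\mathcal T\|_{L^p_{\mathbf x}L^{p'}_{\mathbf r}}$ are therefore $\lesssim\mu_j^2\mu_l^{d-\kappa/2}$. This mixed norm bounds the operator norm. For $j=J$ we argue in the same way from (4.4).

If $l'=J$, the form is deterministic and local. We then use the bounds on its coefficients together with Lemma 4.1(a),(c), which give
$$\|K_k'f\|_\infty+\mu_k\|\nabla K_k'f\|_\infty\le C\mu_k^{-5/p}\|f\|_t\quad\text{on }(0,t)\times\mathcal D. \tag{4.13}$$

The differences are expanded as in Step 1 above, and the bounds on $\Theta\xi$ follow from Lemma 4.1(d). For each $l$ there are only polynomially many choices of indices. Hence the sum of all the normalized random constants has bounded moments, and we take $\Xi$ to be one plus this sum. The statements on time intervals follow from the supports of the kernels. ∎

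### Stability

From now on $\lambda=1$, and $F_j$ denotes the finite sum $\sum_{i\le I}\sum_mF_j^{i,m}$. Since there are no counterterms of order greater than $I$, we have $F_J=\mathcal P$. For the solution $u$ of a scheme, define
$$\eta_j=K_j''\big(\xi+\mathcal P(u)\big),\qquad\Phi_j=\sum_{k\le j}K_k'\eta_k,$$
so that $\Phi_J=u$. Put $\rho_0=2\kappa-\beta$ and
$$\mathcal M(t)=\max_{0\le j\le J}\mu_j^{\rho_0}\|\eta_j\|_t.$$
By (4.13), a mollified solution can explode only if $\mathcal M\to\infty$. We set $\mathcal M=\infty$ from then on, so that $\mathcal M$ is continuous with values in $[0,\infty]$.

**Lemma 4.5.** *Let $\rho>\theta-\beta$, and let $\kappa$ be small enough. There are $C$ and $M_0$ with the following property. Let $M\ge M_0$, let $j_0$ be the least integer with $\mu_{j_0}^\kappa\le1/(2M)$, and suppose that $j_0<J$ and $\Xi\le M$. Let $\mathcal M^<$ be the maximum defining $\mathcal M$, restricted to $j<j_0$, and put*
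$$e_0=\exp(CM^{3/\kappa})\,h^\theta.$$

*(a) If $\mathcal M^<<M$ wherever the solution exists in $[0,t]$, then $\mathcal M(t)\le\max(1,\mathcal M^<(t))$.*

*(b) If $\tilde{\mathcal M}(t)\le M-1$ and $e_0<1$, then $\mathcal M(t)\le\max(1,\tilde{\mathcal M}(t)+e_0)$ and $\|u-\tilde u\|_{\rho,t}\le e_0$.*

*Proof.* For $l\ge j_0$, powers of $M$ and $\Xi$ are bounded by powers of $\mu_l^{-\kappa}$. We write $\mu_l^{b-}$ for $C\mu_l^{b-C'\kappa}$, where $C'$ depends only on $n$ and $I$.

Define $G_l=F_l(\Phi_l)-F_{l-1}(\Phi_{l-1})$. Then
$$\mathcal P(u)=F_j(\Phi_j)+\sum_{l>j}G_l\qquad\text{for every }j. \tag{4.14}$$
Accordingly $\eta_l=\sum_{i=0}^I\eta_l^i+\chi_l$, where
$$\eta_l^0=K_l''\xi,\qquad\eta_l^i=\sum_mK_l''F_{l-1}^{i,m}(\Phi_{l-1})\quad(i\ge1),\qquad\chi_l=\sum_{l'\ge l}K_l''G_{l'}.$$

Insert $\Phi_l=\Phi_{l-1}+\sum_iK_l'\eta_l^i+K_l'\chi_l$ into $F_l(\Phi_l)$ and expand, counting $\eta_l^i$ as being of order $i$. By (4.3), the terms without $\chi_l$ and of total order at most $I$ add up to $F_{l-1}(\Phi_{l-1})$. Hence *every term of $G_l$ either contains $\chi_l$ or has total order greater than $I$.*

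*Step 1: fine scales.* Suppose that $\mathcal M(t)\le M$, and let $l\ge j_0$. Then $\sum_{k\le l}\|\eta_k\|_t\le\mu_l^{\beta-}$. Lemma 4.4 gives $\|\eta_l^i\|_t\le\mu_l^{\beta+i\varepsilon-}$, and hence $\|\chi_l\|_t\le\mu_l^{\beta-}$. Applying Lemma 4.4 to the terms of $G_l$, we obtain for $j\le l$ and $\Theta\in\{K_j'',O_j\}$
$$\|\Theta G_l\|_t\le\mu_j^2\big(\mu_l^{\varepsilon-2-}\|\chi_l\|_t+\mu_l^{d(I+1,0)-}\big).$$
The finite number $\Lambda=\max_{l\ge j_0}\mu_l^{-3}\|\chi_l\|_t$ therefore satisfies
$$\Lambda\le\mu_{j_0}^{\varepsilon-}\Lambda+\mu_{j_0}^{d(I+1,0)-1-}.$$
For small $\kappa$ and large $M_0$ this gives $\Lambda\le1$. Consequently
$$\|\eta_l\|_t\le M\mu_l^{\beta-\kappa}+\mu_l^{\beta+\varepsilon-}+\mu_l^3\le\mu_l^{-\rho_0},\qquad l\ge j_0.$$
Part (a) follows from this and the continuity of $\mathcal M$.

*Step 2: differences.* Suppose that $\mathcal M(t),\tilde{\mathcal M}(t)\le M$, and let
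$$e(t)=h^\theta+\max_j\mu_j^{\rho_0+\theta}\|\delta\eta_j\|_t.$$
Let $l\ge j_0$. In the multilinear expressions above, placing the difference on an operator or on $\Phi_{l-1}$ costs a factor $e(t)\mu_l^{-\theta-}$. So $\|\delta\eta_l^i\|_t\le e(t)\mu_l^{\beta+i\varepsilon-\theta-}$. Using $\|\chi_l\|_t,\|\tilde\chi_l\|_t\le\mu_l^3$ and $d(I+1,0)>1$, we get
$$\|\delta(\Theta G_l)\|_t\le\mu_j^2\big(\mu_l^{\varepsilon-2-}\|\delta\chi_l\|_t+e(t)\mu_l^{1-\theta}\big).$$
Since $\theta<1$, we can sum over $l$ and absorb the first term as in Step 1. This gives
$$\|\delta\chi_l\|_t\le C\mu_l^2e(t),\qquad\sum_{l\ge\max(j,j_0)}\|\delta(\Theta G_l)\|_t\le C\mu_j^2e(t). \tag{4.15}$$

For $j\ge j_0$ it follows that
$$\mu_j^{\rho_0+\theta}\|\delta\eta_j\|_t\le Mh^\theta+\big(\mu_j^{\varepsilon-}+C\mu_j^2\big)e(t)\le Mh^\theta+\tfrac12e(t).$$
For $j<j_0$ we use (4.14) at scale $j_0$, together with (4.15) and the time lag of $K_j''$. This gives
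$$\mu_j^{\rho_0+\theta}\|\delta\eta_j\|_t\le Mh^\theta+\mu_{j_0}^{-4}e(t-\mu_{j_0}^2).$$
Altogether,
$$e(t)\le2(1+M)h^\theta+2\mu_{j_0}^{-4}e(t-\mu_{j_0}^2).$$
Iterating at most $1+T\mu_{j_0}^{-2}$ times yields $e(t)\le\exp(CM^{3/\kappa})h^\theta$.

After enlarging $C$, we have $\mathcal M^<(t)\le\tilde{\mathcal M}(t)+e_0$. Under the hypotheses of (b) this is less than $M$. By (a) and continuity, $\mathcal M$ cannot reach $M$ in $[0,t]$. This proves the first claim of (b).

*Step 3: the error.* For $j\le J$ we have
$$S(\mu_j^2)u=S(\mu_j^2)\Phi_j+O_j\xi+O_j\mathcal P(u).$$
We bound $\delta\Phi_j$ by (4.13) and Lemma 4.1(a), and $\delta(O_j\xi)$ by Lemma 4.4. For the last term we use (4.14) at scale $\max(j,j_0)$, Lemma 4.4 and (4.15). The result is
$$\|S(\mu_j^2)\,\delta u\|_t\le\mu_{j_0}^{-C}e(t)\,\mu_j^{\beta-\theta-C'\kappa}.$$
For $j=J$ the same bound holds for $\delta u=\delta\Phi_J$ itself. Since $S$ is bounded on $L^p(\mathcal D)$, the second claim of (b) follows once $\theta-\beta+C'\kappa\le\rho$. ∎

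**Proof of Theorem 3.1.** Choose $\theta'\in(\theta,\theta_*)$ with $\rho>\theta'-\beta$, and apply the lemmas with $\theta'$ in place of $\theta$.

At level $J$ take $M_J=J^{\kappa/6}$. For large $J$ we then have $j_0<J-1$ and $e_0\le\exp(C\sqrt J)\,2^{-\theta'J}$. For any pair of schemes of level $J$ and any $r$, Lemma 4.4 and Markov's inequality give
$$\mathbb P(\Xi>M_J)\le C_rJ^{-r}. \tag{4.16}$$
By the Borel–Cantelli lemma, almost surely $\Xi\le M_J$ for the pair $(u_{\mu_J},u_{\mu_{J+1}})$ and all large $J$. We work on this event.

For the solution $u_{\mu_J}$ put
$$m_J(t)=\max\Big(1,\ \max_{j<J}\mu_j^{\rho_0}\|\eta_j\|_t\Big),$$
with $m_J(t)=\infty$ after explosion. For $j<J$, the function $\eta_j$ of a scheme does not depend on the level at which the scheme is viewed.

Let $J$ be large, and suppose that $m_J(t)\le M_J-1$. Apply Lemma 4.5(a) to $u_{\mu_J}$, then (b) to the pair, and then (a) to $u_{\mu_{J+1}}$ at level $J+1$. This gives
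$$m_{J+1}(t)\le m_J(t)+e_0,\qquad\|u_{\mu_{J+1}}-u_{\mu_J}\|_{\rho,t}\le e_0. \tag{4.17}$$
The numbers $e_0$ are summable in $J$. So if $m_{J_1}(t)\le M_{J_1}-2$ for one sufficiently large $J_1$, then $m_J(t)\le m_{J_1}(t)+1$ and (4.17) hold for all $J\ge J_1$.

Define
$$T^*=\sup\{t\le T:\ \liminf_{J}m_J(t)<\infty\}.$$
For $j<j_0$ the functions $\eta_j$ vanish on $[0,\mu_{j_0}^2]$. By Lemma 4.5(a) at a large level $J_1$, we thus have $m_{J_1}(t)=1$ for some $t>0$. Hence $T^*>0$.

For $t<T^*$, the sequence $m_J(t)$ is eventually bounded. By (4.17), $u_{\mu_J}$ converges to a limit $u$, and for large $J$
$$\|u-u_{\mu_J}\|_{\rho,t}\le C\exp(C\sqrt J)\,2^{-\theta'J}.$$

Now take any scheme of level $J$, mollified or finite element, and pair it with $u_{\mu_J}$. Suppose that $t<T^*$ and that $J$ exceeds a random threshold, which does not depend on the scheme. If $\Xi\le M_J$ for this pair, Lemma 4.5 shows that the solution of the scheme is within $C\exp(C\sqrt J)2^{-\theta'J}$ of $u$. This quantity is $o(2^{-\theta J})$, so (4.16) proves (a) and (b).

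Finally, for a mollified scheme and $j<J$, we have $\eta_j=U[\vartheta_j-\vartheta_{j-1}]u$. Hence $m_J(t)\le1+C\|u_{\mu_J}\|_{\rho_0,t}$, which proves (c). ∎

**Proof of Corollary 3.2.** By (4.16) and the Borel–Cantelli lemma, almost surely the event $\Xi\le M_J$ in the last part of the proof occurs for all but finitely many $\nu$. The remaining errors are finite. ∎

## 5. Examples

**Example 5.1 (the dynamical $\Phi^4_3$ model).** Let $P(u)=-u^3$ and $\gamma=0$, so that $d(i,m)=i-1-(3-m)/2$. Let $z=K\xi$ and $\mathcal C(\mathbf x,\mathbf y)=\mathbb E\,z(\mathbf x)z(\mathbf y)$. Condition (2.4) gives
$$\mathcal P(u)=-u^3+\Big(3\,\mathcal C(\mathbf x,\mathbf x)-18\int K(\mathbf x,\mathbf y)\,\mathcal C(\mathbf x,\mathbf y)^2\,d\mathbf y\Big)u.$$
These are the familiar one- and two-loop terms, evaluated on the mesh. They depend on time because the equation starts from zero.

Among odd $m$ and $i\ge2$, the pair $(2,1)$ has degree $0$ and all other pairs have degree at least $1$. So $\theta_*=\min(1,2-3/q)$. On every convex polyhedron the method converges with any rate below $1/2$, in the norm with $\rho=1$. On the torus and the cube of Remark 2.3 it converges with any rate below $1$, in the norm with $\rho=3/2$.

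**Example 5.2 (up to criticality).** Let $P(u)=-u^5$. Then $\varepsilon=8\gamma$, so the equation is subcritical exactly when $\gamma>0$. The rule (2.4) subtracts terms of every order $i\le1+(2-\varepsilon)/\varepsilon=1/(4\gamma)$, and it includes gradient terms when $\gamma\le1/16$. Theorem 3.1 applies for all $\gamma\in(0,1/4)$ on the torus and the cube of Remark 2.3. It applies for $\gamma\in(3/32,1/4)$ on every convex polyhedron.

## Appendix A. Proof of Lemma 4.1

It suffices to compare each scheme with the exact kernel $S(t-s)1_{s<t}$ and the exact noise $B\,dW$. In Steps 1 and 2, $U$ belongs to the finite element scheme, and all statements also hold for the adjoint operators. Let $I_h$ be the nodal interpolant, and put
$$\mathcal E(t,s)=U(t,s)-S(t-s),\qquad\Gamma_\mu(x,y)=\mu^{-3}e^{-c|x-y|/\mu}.$$

*Step 1: weighted stability.* This is the classical superapproximation argument. Let $h\le\mu\le1$ and $\omega=e^\varphi$, where $\varphi$ has Lipschitz constant $c_0/\mu$ with $c_0$ small. For $v\in V_h$, subtracting a constant from $\omega^2$ on each simplex gives
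$$\|\omega^{-1}(I-I_h)(\omega^2v)\|+h\|\omega^{-1}\nabla(I-I_h)(\omega^2v)\|\le Cc_0\frac h\mu\|\omega v\|.$$
For $v=\pi_hf$ we have $\|\omega v\|^2=(f,I_h(\omega^2v))+(v,(I-I_h)(\omega^2v))$. Hence $\|\omega\pi_hf\|\le C\|\omega f\|$.

Applying this with $\omega^{-1}$ and using the inverse inequality, we find
$$\|\omega^{-1}\nabla(I-\pi_h)(\omega^2v)\|\le Cc_0\mu^{-1}\|\omega v\|,\qquad v\in V_h.$$
By ellipticity and Young's inequality,
$$(A_{j,h}v,\omega^2v)=a_j(v,\pi_h(\omega^2v))\ge-C(1+c_0^2\mu^{-2})\|\omega v\|^2.$$
It follows that, for $t-s\le C\mu^2$ and $1+z\ge\mu^{-2}$,
$$\|\omega U(t,s)f\|\le C\|\omega f\|,\qquad\|\omega(z+A_{2,h})^{-1}\pi_hf\|\le\frac C{1+z}\|\omega f\|. \tag{A.1}$$
For bounded $z$ the weight is comparable to a constant, and the second bound follows from coercivity. The same bounds hold for the continuous operators.

Inverse inequalities in both variables turn (A.1) into
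$$|U(t,s)(x,y)|+h|\nabla_xU(t,s)(x,y)|\le Ch^{-3}e^{-c|x-y|/\max(h,\sqrt{t-s})}. \tag{A.2}$$

*Step 2: pointwise bounds.* Let $\mu=\sqrt{t-s}$ and $A=A_1$. The Gaussian bounds give $\|A^kS(\mu^2)(\cdot,y)\|_{L^q}\le C\mu^{-3-2k+3/q}$. We apply (N2) and the Sobolev embedding on balls of radius $\mu$, and interpolate with the Gaussian bound. For $k=0,1$ this gives
$$\mu^{2k}A^kS(\mu^2)(\cdot,y)\text{ has rescaled }C^\sigma\text{ norm at most }C\Gamma_\mu(x,y)\text{ on }\mathcal D\cap B(x,\mu). \tag{A.3}$$
We claim that, for $\mu\ge h$,
$$|\mathcal E(t,s)(x,y)|+h|\nabla_x\mathcal E(t,s)(x,y)|\le C(h/\mu)^\sigma\Gamma_\mu(x,y). \tag{A.4}$$

We use three facts. The first is the standard nonsmooth data estimate $\|\mathcal Ef\|\le C(h/\mu)^2\|f\|$; see [12] and [28, Chapter 9].

Second, let $r\in\{2,q\}$, and suppose that $U$ is uniformly bounded on $L^r$. Put $y(t)=S(t)f$. The difference $U(t_\nu,0)f-R_hy(t_\nu)$ solves the backward Euler scheme with initial value $\pi_h(I-R_h)f$ and forcing
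$$\pi_h\big[y'(t_{\nu+1})-R_h(y(t_{\nu+1})-y(t_\nu))/\Delta t\big].$$
By (N2) and (N3), the bracket is at most $Ch^2\|A^2f\|_{L^r}$ in $L^r$. Rounding $t$ and $s$ to the grid costs $C\Delta t\|Af\|_{L^r}$. So, for all $t\ge s$,
$$\|\mathcal Ef\|_{L^r}\le Ch^2\big(\|Af\|_{L^r}+\mu^2\|A^2f\|_{L^r}\big). \tag{A.5}$$

Third, comparing with $I_hS(\mu^2)f$ and using the inverse inequality gives
$$\|\mathcal Ef\|_{L^\infty}\le Ch^{-3/r}\big(\|\mathcal Ef\|_{L^r}+h^2\|AS(\mu^2)f\|_{L^r}\big).$$

Split $[s,t]$ into three equal parts, and write
$$\mathcal E=U_1\mathcal E_2U_3+\mathcal E_1S_2U_3+S_1S_2\mathcal E_3.$$
The three facts give
$$\|U_1\|_{L^2\to L^\infty}\le C\mu^{-3/2},\qquad\|\mathcal E_1S_2\|_{L^2\to L^\infty}\le C(h/\mu)^{2-3/r}\mu^{-3/2}.$$
By duality, the same bounds hold for $U_3$ and $S_2\mathcal E_3$ from $L^1$ to $L^2$. Hence $|\mathcal E(x,y)|\le C(h/\mu)^{2-3/r}\mu^{-3}$.

A geometric mean with (A.2) and the Gaussian bound restores the exponential decay, with an arbitrarily small loss in the exponent of $h/\mu$. Taking $r=2$ first shows that $|U|\le C\Gamma_{\max(h,\mu)}$, so $U$ is bounded on $L^q$. Taking $r=q$ then gives the first bound in (A.4). The gradient bound follows from it, from (A.3), and from the inverse inequality applied to $(U-I_hS)(\cdot,y)$.

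*Step 3: parts (a) to (c).* The kernel $K_j'(\cdot,\mathbf r)$ is the exact one plus an error. The exact one satisfies the first bound in (a) by (A.3). For the error we use (A.4), and the fact that a function with $|\phi|+h|\nabla\phi|\le(h/\mu_j)^\varsigma$ has bounded norm of exponent $\varsigma$. Taking $\varsigma=\sigma$ and $\varsigma=\sigma-\theta$ proves (a).

Part (b) for $K_j''$ follows from (A.3) and (A.4). Part (c) follows from (A.2) and (A.3), because $|\mathbf x-\mathbf y|^{-4}$ is locally in $L^{p'}$ for $p>5$.

The kernel $O_j(\mathbf x,\cdot)$ equals $1_{s<\underline t}\,U(t,s)^*S(\mu_j^2)(x,\cdot)$ times a smooth function of $(t-s)/\mu_j^2$ that vanishes for $t-s>4\mu_j^2$. It is bounded by $C\Gamma_{\mu_j}$. By (A.5) with $r=2$, its distance in $H$ from the exact kernel is at most $C(h/\mu_j)^2\mu_j^{-3/2}$, except when $s\in[t-\Delta t,t]$. So the space-time $L^2$ distance is at most $C(h/\mu_j)\mu_j^{-1/2}$. Since $\theta<1$, Hölder's inequality gives (b).

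In all cases (b) holds even with the weight $e^{c|\mathbf x-\cdot|/\mu_j}$.

*Step 4: the noise.* Let $\mathsf B$ be $B_h$ or $S(\ell^2)B$, and let $\mu=\mu_j$ and $\omega=\omega_{j,x}$. Let $\psi$ be a function on $\mathcal D$ with $\|e^{c|x-\cdot|/\mu}\psi\|\le1$. Call $\psi$ *smooth* if also $\|A_1^*\psi\|\le C\mu^{-2}$. We claim that
$$\|\omega\mathsf B^*\psi\|\le C\mu^{2\gamma},\qquad\|\omega(\mathsf B-B)^*\psi\|\le C(h/\mu)\mu^{2\gamma}\quad\text{for smooth }\psi. \tag{A.6}$$

For $\gamma>0$, the Gaussian bounds give $|B(y,y')|\le C|y-y'|^{2\gamma-3}$. The part of the kernel with $|y-y'|\le\mu$ is handled by Young's inequality. The rest contributes at most $C\mu^{3/2}(\mu+|x-y|)^{2\gamma-3}$ to $|B^*\psi(y)|$. Since $a<3/2-2\gamma$, we obtain $\|\omega B^*\psi\|\le C\mu^{2\gamma}$. For $\gamma=0$ this bound is trivial.

For smooth $\psi$, both $(S(\ell^2)^*-I)\psi$ and $(\pi_h-I)\psi$ have norm at most $C(h/\mu)^2$. They are also bounded in the exponentially weighted norm, by Step 1. Hölder's inequality now proves (A.6) for the mollified scheme, and for $B_h$ when $\gamma=0$.

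It remains to treat $B_h$ for $\gamma>0$. By (2.1) and $\omega\le Ch^{-3/2}$, we may replace $B_h$ by $A_{2,h}^{-\gamma}\pi_h$. Write $A=A_2^*$, with Galerkin operator $A_h$ and Ritz projection $R_h$. Then
$$(A^{-\gamma}-A_h^{-\gamma}\pi_h)\psi=\frac{\sin\pi\gamma}\pi\int_0^\infty z^{-\gamma}e_z\,dz,$$
where
$$e_z=(z+A)^{-1}\psi-(z+A_h)^{-1}\pi_h\psi=\big[I-z(z+A_h)^{-1}\pi_h\big](I-R_h)(z+A)^{-1}\psi.$$

Put $\bar\mu=\max(\mu,(1+z)^{-1/2})$. By (A.1), $\|e^{c|x-\cdot|/\bar\mu}e_z\|\le C/(1+z)$. Suppose that $1+z\le\mu^{-2}$ or that $\psi$ is smooth. Then the last identity gives $\|e_z\|\le C(h/\bar\mu)^2/(1+z)$, and Hölder's inequality yields
$$\|\omega e_z\|\le\frac C{1+z}\Big(\frac h\mu\Big)^{3/2}\Big(\frac\mu{\bar\mu}\Big)^{3/2-a}.$$
In the remaining case we use $\|\omega e_z\|\le C/(1+z)$. Since $0<2\gamma<3/2-a$,
$$\int_0^\infty\frac{z^{-\gamma}}{1+z}\Big(\frac\mu{\bar\mu}\Big)^{3/2-a}dz\le C\mu^{2\gamma}.$$
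This proves (A.6).

To prove (d), let $j<J$ and $\Psi=\Theta(\mathbf x,\cdot)$. Then $\Theta\xi(\mathbf x)$ is a centred Gaussian variable with Malliavin derivative $\mathsf B^*\bar\Psi(s)$. Here $\bar\Psi(s)$ is the average of $\Psi$ over a time interval of length at most $h^2$ containing $s$. By (b) and (A.6),
$$\|\Theta\xi(\mathbf x)\|_{j,x}\le C\mu_j^{2\gamma-1/2}=C\mu_j^\beta.$$

For the difference we make three replacements.

1. We replace $\Psi$ by the exact kernel, using (b).
2. We remove the time average. The exact kernel is Lipschitz in time on the scale $\mu_j^2$, apart from at most two jumps. So the relative $L^2$ error is at most $Ch/\mu_j$.
3. We replace $\mathsf B$ by $B$, using the second bound in (A.6). This applies because the time slices of the exact kernel are smooth after normalization.

Each replacement costs at most $C(h/\mu_j)^\theta\mu_j^\beta$.

Finally let $j=J$, and let $\psi$ be $\pi_h(x,\cdot)$ or $S(\ell^2)(x,\cdot)$. This function has exponentially weighted norm at most $Ch^{-3/2}$. The Malliavin derivative of $h^2\xi(\mathbf x)$ is a bounded multiple of $B_h^*\psi$, respectively $B^*\psi$, on a time interval of length at most $h^2$. Hence $\|h^2\xi(\mathbf x)\|_{J,x}\le Ch^{1+2\gamma-3/2}=Ch^\beta$. ∎
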